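# The doubly discrete smoke ring flow converges at the critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoffmann constructed an integrable discrete-time evolution of polygons and proposed it as a discretization of the smoke ring flow. We prove that it converges to the smoke ring flow for every curve with periodic unit tangent in the scaling-critical space $H^{1/2}$. No smallness is assumed, and no relation between mesh and time step. The exponent $1/2$ is sharp. As a consequence, the binormal flow and the Schrödinger map equation from the circle to $S^2$ are globally well posed at the critical regularity. We also extend Hoffmann's theorem on elastic curves to any number of Bäcklund transformations.

## 1. Known results

The smoke ring flow of a unit-speed curve $\gamma$, with tangent $T=\gamma'$, is
$$\gamma_t=T\times T',\qquad\text{so that}\qquad T_t=(T\times T')'. \tag{1}$$
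The second equation is the Schrödinger map equation. Its scaling-critical space is $H^{1/2}$.

The main result of Hoffmann [H] is a doubly discrete version of (1), in which a time step is a pair of Bäcklund transformations of a polygon. He obtains the step when the folding angle is close enough to $\pi/2$, depending on the polygon. As evidence that it discretizes (1), he notes that the complex curvature obeys the Ablowitz–Ladik equation. He also proves that discrete elastic curves move rigidly under it, as they do under the semi-discrete flow.

The best related results that I know are the following.

* **The scheme.** Pinkall, Springborn and Weißmann [PSW] allowed general parameters and derived (1) by a formal expansion. I know of no convergence theorem, even for smooth curves.
* **Other discretizations.** Banica, Maierhofer and Schratz [BMS] prove convergence of a different integrator for $T\in H^s$, $s>5/2$. Killip, Ouyang, Vişan and Wu [KOVW] prove the continuum limit of the continuous-time Ablowitz–Ladik system for $L^2(\mathbb R)$ data. This is the level $T\in H^1$.
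* **The periodic Cauchy problem.** Equation (1) is globally well posed for $T\in H^2$ and has weak solutions for $T\in H^1$; see [SSB, DW, M] and the account in [JS, §1.2]. Bourgain's $L^2$ theory for the cubic Schrödinger equation [B] also corresponds to $T\in H^1$. Jerrard and Smets [JS] point out the gap down to $H^{1/2}$. They prove weak–strong stability up to translations, and discontinuity of the flow for the weak $H^{1/2}$ topology. On the line, the cubic Schrödinger equation is well posed in all subcritical Sobolev spaces [HKV].
* **Elastic curves.** Hoffmann, Sageman-Furnas and Steinmeier [HSS, Theorem 3.9] prove that the polygons invariant under two Bäcklund transformations are exactly the elastic rods. They leave open the relation between $n$ transformations and a hierarchy of flows. Planar area-constrained elastic curves are treated in [HSSz].

## 2. The new results

### Curves and polygons

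Let $\mathbb T=\mathbb R/\mathbb Z$. Let $\mathcal X$ be the set of curves $\gamma:\mathbb R\to\mathbb R^3$ with $T=\gamma'\in H^{1/2}(\mathbb T;S^2)$. The curves may or may not be closed.

A *polygon of mesh* $h=1/N$ is a sequence $\gamma_k\in\mathbb R^3$ whose tangents $T_k=(\gamma_{k+1}-\gamma_k)/h$ are $N$-periodic unit vectors. For a sequence $f$, let $If$ be the piecewise linear function with $If(kh)=f_k$. We represent a curve by $(\gamma(0),T)$ and a polygon by $(\gamma_0,IT)$. We write $\operatorname{dist}$ for the distance in $\mathbb R^3\times H^{1/2}$.

### The scheme

For a vector $x$ let $\sigma(x)=\sum x_i\sigma_i$, with the Pauli matrices $\sigma_i$. Thus $\sigma(x)\sigma(y)=\langle x,y\rangle+i\sigma(x\times y)$. We identify $v\in S^2$ with the $+1$ eigenline of $\sigma(v)$ in $\mathbb C^2$. Then $-v$ is the orthogonal line.

Let $\mu=l+ir$ with $l>0$. A *Bäcklund transform* with parameter $\mu$ is a sequence $\tilde\gamma_k=\gamma_k-lv_k$, $|v_k|=1$, such that for all $\zeta$
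$$\tilde L_kB_k=B_{k+1}L_k,\qquad L_k(\zeta)=\zeta+h\sigma(T_k),\quad B_k(\zeta)=\zeta-ir-l\sigma(v_k). \tag{2}$$
Regard a vector $x$ as the imaginary quaternion $-i\sigma(x)$ and put $\zeta=i\lambda$. Then $L_k=i(\lambda+hT_k)$ and $B_k=i(\lambda-r-lv_k)$, so (2) is Hoffmann's Lax equation.

Call $\mu$ *admissible* if the eigenvalues of the monodromy $M_k(\mu)=L_{k+N-1}(\mu)\cdots L_k(\mu)$ satisfy $|\Lambda_+|>|\Lambda_-|$. Taking $v_k$ to be the dominant eigenline then gives an invertible transformation $\mathcal B_\mu$ (Lemma 2). The **doubly discrete smoke ring flow** is
$$\Phi_\mu=\mathcal B_\mu\mathcal B_{\bar\mu}^{-1},\qquad\text{with time step }\tau=lr .$$
Hoffmann's flow is the case $l=h$ with $r/h$ small. The expansion in [PSW] uses $|r|=l$.

The semi-discrete flow, with time oriented as in (1), is
$$\dot\gamma_k=\frac2h\,\frac{T_{k-1}\times T_k}{1+\langle T_{k-1},T_k\rangle}. \tag{3}$$
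Below, $[x]$ denotes $x$ rounded towards zero.

**Theorem A.** There is a one-parameter group $S_t:\mathcal X\to\mathcal X$ with the following properties.

1. **Convergence.** Let $\gamma\in\mathcal X$, and let $\gamma^j$ be polygons of mesh $h_j$ with $\operatorname{dist}(\gamma^j,\gamma)\to0$. Let $\mu_j=l_j+ir_j$ with $h_j\le l_j\to0$ and $0<r_j\le l_j$. For large $j$, the polygon $\Phi_{\mu_j}^n\gamma^j$ is defined for all $n\in\mathbb Z$. For every $t_*<\infty$,
$$\sup_{|t|\le t_*}\operatorname{dist}\big(\Phi_{\mu_j}^{[t/\tau_j]}\gamma^j,\;S_t\gamma\big)\longrightarrow0 .$$
2. **Semi-discrete flow.** The solutions of (3) with data $\gamma^j$ converge to $S_t\gamma$ in the same sense.
3. **Critical well-posedness.** The map $(t,\gamma)\mapsto S_t\gamma$ is continuous. The curve $S_t\gamma$ solves (1) in distributions, and it is the classical solution when $\gamma$ is smooth. The tangents of an entire orbit form a precompact subset of $H^{1/2}$.
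4. **Sharpness.** Part 1 fails, even for smooth $\gamma$, if the initial tangents are only assumed to converge weakly in $H^{1/2}$, and hence strongly in $H^s$ for every $s<1/2$.

Every sequence of time steps $\tau_j\to0$ is allowed: take $l_j=\max(h_j,\sqrt{\tau_j})$ and $r_j=\tau_j/l_j$. Well-posedness means that $S_t$ is the unique continuous extension of the smooth flow. I do not claim uniqueness among all distributional solutions.

The second result extends the elastic curve theorems of [H, HSS]. Here $h=1$, periodicity is not required, and $\gamma$ is *regular*, meaning $T_k\ne-T_{k-1}$. Following [HSS], call $\gamma$ *$n$-invariant* if a chain of $n$ Bäcklund transformations carries it to its image under a proper rigid motion. To exclude chains that cancel, we require the product of their matrices $B_k(\zeta)$ to be non-scalar.

The flows of the semi-discrete hierarchy are the real and imaginary parts of local vector fields $Y^{(0)},Y^{(1)},\dots$, defined in §7. The first is
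$$Y_k^{(0)}=\frac{T_{k-1}+T_k+i\,T_{k-1}\times T_k}{1+\langle T_{k-1},T_k\rangle},$$
whose two parts are the tangential flow and half the flow (3).

**Theorem B.** Let $m\ge1$. A regular polygon is $2m$-invariant if and only if some nontrivial real linear combination of $\operatorname{Re}Y^{(j)},\operatorname{Im}Y^{(j)}$, $0\le j<m$, acts on it as an infinitesimal rigid motion. It is $(2m-1)$-invariant if and only if this motion can be taken to be a translation (possibly zero).

**Method.** Theorem A adapts the method of commuting flows of Killip and Vişan [KV] to discrete time. Bianchi permutability lets us compare different time steps without any stability estimate. The use of spectral invariants to control high frequencies comes from [KVZ, KV]. Our invariant is a discrete analogue of the length of the rear track in the bicycle model [BLPT].

We use two standard facts.

* Smooth maps are dense in $H^{1/2}(\mathbb T;S^2)$ [BN]. Sampling them shows that every $\gamma\in\mathcal X$ is a limit of polygons with $h\to0$.
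* Smooth periodic data have global smooth solutions of (1), which conserve $\|T'\|_{L^2}$ ([DW], [JS, §1]).

## 3. Algebra

The two lemmas of this section are essentially in [H, PSW]. We prove them in the form needed here. Recall that a real quaternion that annihilates a line of $\mathbb C^2$ is zero.

**Lemma 1.** If $L_k(\mu)v_k\subset v_{k+1}$ for all $k$, then $\tilde\gamma=\gamma-lv$ satisfies (2) and has unit tangents.

*Proof.* Since $h\tilde T_k=hT_k-l(v_{k+1}-v_k)$, the difference $\tilde L_kB_k-B_{k+1}L_k$ is independent of $\zeta$. It is a real quaternion. Evaluating at $\zeta=\mu$ shows that it annihilates $v_k$, so it vanishes. Taking determinants in (2) gives $|\tilde T_k|=1$. ∎

Let $\operatorname{Iso}(\gamma)$ be the set of polygons having the same mesh, the same vector $\gamma_N-\gamma_0$ and the same polynomial $\operatorname{tr}M_0(\zeta)$ as $\gamma$. Since $\det M_k=(\zeta^2-h^2)^N$, admissibility and the numbers $\Lambda_\pm$ depend only on this set.

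**Lemma 2.** For admissible parameters, the maps $\mathcal B_\mu$ are commuting bijections of $\operatorname{Iso}(\gamma)$. The inverse of $\mathcal B_\mu$ is the transformation given by the $\Lambda_-$ eigenlines.

*Proof.* Let $v_k$ be the eigenline of $M_k(\mu)$ for one fixed eigenvalue. Since $M_{k+1}L_k=L_kM_k$, Lemma 1 applies. Periodicity gives $\tilde M_kB_k=B_kM_k$, so $\tilde\gamma\in\operatorname{Iso}(\gamma)$.

The matrix $B_k(\mu)$ has kernel $v_k$ and image $-v_k$. Hence $-v_k$ is the eigenline of $\tilde M_k(\mu)$ for the other eigenvalue. Transforming $\tilde\gamma$ with it returns $\gamma$. This proves the statement about inverses.

Let $\mu\ne\mu'$ be admissible, with dominant lines $v_k,v'_k$. The matrix $B_k(\mu')$ is invertible, so it carries $v_k'$ to the dominant line of $\tilde M_k(\mu')$. Thus, in either order of the two transformations, the product of the two $B$-matrices annihilates $v_k$ at $\mu$ and $v'_k$ at $\mu'$.

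The difference of the two products is a quaternionic polynomial in $\lambda$ of degree at most one. Its determinant is a real polynomial of degree at most two, vanishing at $-i\mu$, $-i\mu'$ and their conjugates. So the difference is zero. Its linear coefficient shows that the total displacements agree. ∎

## 4. Bounds uniform in time and mesh

In §§4–5 all implicit constants are absolute.

### Norms

For $f\in L^2(\mathbb T)$, with frequencies $\xi\in2\pi\mathbb Z$, set
$$K(f,l)^2=\min_{g\in H^1}\big(\|f-g\|_{L^2}^2+l^2\|g'\|_{L^2}^2\big)=\sum_\xi\frac{l^2\xi^2}{1+l^2\xi^2}|\hat f(\xi)|^2,$$
$$E(f,\delta)=\int_0^\delta K(f,l)^2\frac{dl}{l^2}=\sum_\xi|\xi|\arctan(\delta|\xi|)\,|\hat f(\xi)|^2 .$$
For $0<l\le1$ the Fourier formulas give
$$K(f,l)^2\le lE(f,l),\qquad E(f,l)\le l\|f'\|_{L^2}^2,\qquad \|f\|_{H^{1/2}}^2\lesssim l^{-1}\|f\|_{L^2}^2+E(f,l). \tag{4}$$
They also show that an $L^2$-bounded set is precompact in $H^{1/2}$ exactly when $E(f,\delta)\to0$ uniformly on it as $\delta\to0$.

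For periodic sequences put $\|f\|^2=h\sum|f_k|^2$ and $\|f\|_1=h\sum|f_k|$, summing over a period. Put $Df_k=(f_{k+1}-f_k)/h$. Write $K(f,l)$ and $E(f,l)$ for the values on $If$. For $l\ge h$,
$$K(f,l)\approx\min_g\big(\|f-g\|+l\|Dg\|\big), \tag{5}$$
where $g$ runs over periodic sequences. Indeed, $\|If\|_{L^2}\approx\|f\|$ and $\|(If)'\|_{L^2}=\|Df\|$. In the other direction, the samples $g$ of a function $G\in H^1$ satisfy $\|Dg\|\le\|G'\|_{L^2}$ and $\|Ig-G\|_{L^2}\le h\|G'\|_{L^2}$.

Let $f^\flat$ be the step function equal to $f_k$ on $[kh,(k+1)h)$. We have
$$\begin{gathered}\|If-f^\flat\|_{L^2}\le h\|Df\|\lesssim K(f,h),\qquad \|If-f^\flat\|_{H^{-1}}\lesssim h\|f\|,\\ \|If\|_{H^{-1}}\lesssim\|f\|_1,\qquad \|IDf\|_{H^{s-1}}\le\|If\|_{H^s}.\end{gathered}\tag{6}$$
The first follows from (5), and the next two by pairing with an $H^1$ function. The last holds because $IDf$ is a difference quotient of $If$.

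### One edge

From now on
$$h\le l\le1,\qquad |r|\le l,\qquad \kappa=h/l,\qquad p=l+h,\qquad a=\frac{|\mu-h|}{|\mu+h|}.$$
Then $l^2\le|\mu+h|^2=p^2+r^2\le5l^2$. Since $1-a^2=4lh/|\mu+h|^2$, we get $a\le1-2\kappa/5$.

Fix a tangent $T\in S^2$ and let $L=\mu+h\sigma(T)$. For $v\in S^2$ put
$$x(v)=\frac{lh|T-v|^2}{|\mu+h|^2}\le\kappa|T-v|^2,\qquad \Delta(v)=|\mu+h|^2(1-x(v)).$$
Expand $L(1+\sigma(v))L^*$. The scalar part shows that $|L\psi|^2=\Delta(v)|\psi|^2$ for $\psi\in v$. When $\Delta(v)>0$, the vector part shows that the line $F(v)=Lv$ is given by
$$\Delta(v)F(v)=(|\mu|^2-h^2)v+2h\big(l+h\langle T,v\rangle\big)T+2hr\,T\times v. \tag{7}$$
Using $\langle T,v\rangle=1-\frac12|T-v|^2$, this rearranges to
$$(p^2+r^2)\frac{F(v)-v}{h}=2p(T-v)+2r\,T\times v+|T-v|^2\big(lF(v)-hT\big). \tag{8}$$
In particular,
$$|F(v)-v|\lesssim\kappa|T-v|. \tag{9}$$
For unit vectors $\psi\in v$ and $\phi\in w$ we have $|v-w|=2|\det(\psi,\phi)|$. Therefore
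$$|F(v)-F(w)|=\frac{a\,|v-w|}{\sqrt{(1-x(v))(1-x(w))}}. \tag{10}$$
We write $F_k,x_k,\Delta_k$ when $T=T_k$.

### A coercive invariant

Let $\mu$ be admissible, with dominant lines $v_k$. Since $|\Lambda_+|^2=\prod\Delta_k(v_k)$ is nonzero, we have $v_{k+1}=F_k(v_k)$. Define
$$\alpha(\mu)=\log\frac{|\mu+h|^{2N}}{|\Lambda_+|^2}=-\sum_{k=0}^{N-1}\log\big(1-x_k(v_k)\big).$$
This number is constant on $\operatorname{Iso}(\gamma)$. Now $\sum x_k(v_k)\approx\|T-v\|^2/l$ and $-\log(1-x)\ge x$. Together with (5) and (9), this gives
$$K(T,l)^2+l^2\|Dv\|^2\lesssim\|T-v\|^2\lesssim l\,\alpha(\mu). \tag{11}$$
No smallness is needed in (11). The reverse inequality does need smallness, but we shall apply it only to the initial polygon. Its proof is a quantitative version of Hoffmann's fixed point argument.

**Lemma 3.** There is an absolute $\varepsilon_0\in(0,1)$ such that, if $K(T,l)^2\le\varepsilon_0l$, then $\mu$ is admissible and
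$$\alpha(\mu)\lesssim K(T,l)^2/l,\qquad \alpha(\mu)\le\tfrac15,\qquad|\Lambda_-/\Lambda_+|\le e^{-1/5}.$$

*Proof.* Write $K=K(T,l)$ and $\varepsilon=K^2/l$. By (5), choose $g$ with $\|T-g\|+l\|Dg\|\lesssim K$. The sequence $\varphi=1-|g|$ satisfies
$$\max\varphi_k^2\le\|\varphi\|^2+2\|\varphi\|\,\|D\varphi\|\lesssim\varepsilon .$$
So $|g_k|\ge1/2$ if $\varepsilon_0$ is small. Put $w=g/|g|$ and $f_k=|T_k-w_k|+l|Dw_k|$. Then $\|f\|\lesssim K$, that is, $\kappa\sum f_k^2\lesssim\varepsilon$.

Suppose $|v-w_k|\le1/5$. Both $x_k(v)$ and $x_k(w_k)$ are at most
$$X=2\kappa\big(\tfrac1{25}+|T_k-w_k|^2\big)\le\tfrac2{25}+C\varepsilon\le\tfrac12 .$$
By (10), $|F_k(v)-F_k(w_k)|\le(a+2X)|v-w_k|$. By (9), $|F_k(w_k)-w_{k+1}|\lesssim\kappa f_k$. Since $|T_k-w_k|^2\le2f_k$, we obtain
$$|F_k(v)-w_{k+1}|\le(1-\kappa/5)|v-w_k|+C_1\kappa f_k. \tag{12}$$

Let $y_k=C_1\kappa\sum_{n\ge0}(1-\kappa/5)^nf_{k-1-n}$. This sequence is periodic and satisfies $y_{k+1}=(1-\kappa/5)y_k+C_1\kappa f_k$. Young's inequality gives $\|y\|\lesssim K$. Cauchy–Schwarz and $\kappa N\ge1$ give $\max y_k^2\lesssim\varepsilon$, so we may assume $y_k\le1/5$.

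By (12), $F_k$ maps the spherical cap $\{|v-w_k|\le y_k\}$ continuously into the next cap. Brouwer's theorem gives a periodic solution of $v_{k+1}=F_k(v_k)$ inside the caps. It satisfies $\|T-v\|\lesssim K$ and $x_k(v_k)\le1/2$. Hence
$$\alpha':=-\sum\log(1-x_k(v_k))\lesssim\varepsilon,$$
and we may assume $\alpha'\le1/5$.

The line $v_0$ is an eigenline of $M_0(\mu)$. Its eigenvalue $\Lambda$ satisfies
$$|\det M_0(\mu)|/|\Lambda|^2=a^Ne^{\alpha'}\le e^{-2/5+1/5}.$$
So $\Lambda$ is strictly dominant and $\alpha'=\alpha(\mu)$. ∎

**Proposition 4.** Let $\gamma^0$ be a polygon whose tangents satisfy $E(T^0,\delta_0)\le\varepsilon_0$, where $h\le\delta_0\le1$. Then every $\mu$ with $h\le l\le\delta_0$ and $|r|\le l$ is admissible and satisfies the conclusions of Lemma 3 for $T^0$. In particular, all iterates $\Phi_\mu^n\gamma^0$ exist. The tangents $U$ of any polygon in $\operatorname{Iso}(\gamma^0)$ satisfy
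$$K(U,l)\lesssim K(T^0,l),\qquad E(U,l)\lesssim E(T^0,l)\qquad(0<l\le\delta_0).$$

*Proof.* By (4), Lemma 3 applies to $\gamma^0$. For $l\ge h$, (11) gives $K(U,l)^2\lesssim l\alpha(l)\lesssim K(T^0,l)^2$. For $l<h$, use (6) and the fact that $K(f,l)/l$ decreases in $l$:
$$K(U,l)\le l\|DU\|\lesssim\tfrac lhK(U,h)\lesssim\tfrac lhK(T^0,h)\le K(T^0,l).$$
Integrating in $l$ gives the bound on $E$. ∎

## 5. Consistency in $H^{1/2}$

Put $\mathcal N(f)=f\times f'$. Multiplication by an $H^1$ function is bounded on $L^2$ and on $H^1$, hence on $H^{1/2}$. By duality, $\mathcal N$ maps $H^{1/2}$ to $H^{-1}$, and
$$\|\mathcal N(f)-\mathcal N(g)\|_{H^{-1}}\lesssim\big(\|f\|_{H^{1/2}}+\|g\|_{H^{1/2}}\big)\|f-g\|_{H^{1/2}}. \tag{13}$$

**Proposition 5.** In the setting of Proposition 4, let $h\le l\le\delta_0$ and $0<r\le l$. Every $\eta\in\operatorname{Iso}(\gamma^0)$, with tangents $U$, satisfies
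$$\big\|I(\Phi_\mu\eta-\eta)-\tau\mathcal N(IU)\big\|_{H^{-1}}\lesssim\tau\,\delta_0^{-1/2}E(T^0,l)^{1/2}.$$

*Proof.* Put $K=K(T^0,l)$ and $\omega=E(T^0,l)^{1/2}\le1$, so that $K^2\le l\omega^2$. Let $\chi=\mathcal B_{\bar\mu}^{-1}\eta$. Let $T$ be its tangents, and let $v,u$ be its dominant lines for $\mu,\bar\mu$ respectively. With $z=v-u$ we have
$$\eta=\chi-lu,\qquad\Phi_\mu\eta-\eta=-lz.$$
By (11) and Lemma 3,
$$\|T-v\|+\|T-u\|+l\|Dv\|+l\|Du\|\lesssim K. \tag{14}$$

*Step 1: the size of $z$.* Replacing $\mu$ by $\bar\mu$ changes only the sign of the last term of (7). Also $\Delta_k(u_k)\gtrsim l^2$, since $\alpha(\bar\mu)\le1/5$. So (7) and (10) give
$$|z_{k+1}|\le ae^{b_k}|z_k|+C\kappa\frac rl|T_k-u_k|,$$
where $b_k=-\frac12\log\big((1-x_k(v_k))(1-x_k(u_k))\big)\ge0$.

The $b_k$ sum to at most $1/5$ over a period. Since $h\le\kappa$, a product of $n$ consecutive factors $ae^{b_k}$ is at most
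$$e^{-2\kappa n/5+(1+nh)/5}\lesssim e^{-\kappa n/5}.$$
Iterating backwards and applying Young's inequality yields
$$\|z\|\lesssim (r/l)K. \tag{15}$$

*Step 2: an equation for $z$.* Put $R_v=|T-v|^2(lv_+-hT)$, where $(v_+)_k=v_{k+1}$. Equation (8) reads
$$(p^2+r^2)Dv=2p(T-v)+2r\,T\times v+R_v. \tag{16}$$
Taking the cross product with $v$ gives
$$(p^2+r^2)\,v\times Dv=-2p\,T\times v+2r(T-v)+O(l|T-v|^2).$$
Eliminating $T-v$ between these two equations gives
$$2\,T\times v=rDv-p\,v\times Dv+O(|T-v|^2). \tag{17}$$
Equations (16) and (17) hold for $u$ with $-r$ in place of $r$. Moreover,
$$|R_v-R_u|\lesssim l\big(|T-v|+|T-u|\big)\big(|z|+|z_+|\big),$$
so $\|R_v-R_u\|_1\lesssim rK^2$ by (14) and (15).

Subtract the two versions of (16) and insert the two versions of (17). The terms $r^2Dz$ cancel. After multiplying by $l/(2p)$ we get
$$-lz=\frac\tau2(v\times Dv+u\times Du)+\frac{lp}2Dz+R,\qquad\|R\|_1\lesssim rK^2\le\tau\omega^2. \tag{18}$$

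*Step 3: the estimate in $H^{-1}$.* By (6) and (15), $lp\|IDz\|_{H^{-1}}\lesssim\tau K\le\tau\omega$.

Next, $\mathcal N(Iv)=(v\times Dv)^\flat$ exactly. By (6), this differs from $I(v\times Dv)$ in $H^{-1}$ by $O(h\|Dv\|)=O(\omega)$. The same holds for $u$.

Finally, $U=T-lDu$, so $\|v-U\|\lesssim K$. By (4), (14) and Proposition 4,
$$\|Iv-IU\|_{H^{1/2}}^2\lesssim K^2/l+l\|Dv\|^2+E(U,l)\lesssim\omega^2,$$
and likewise for $u$. Also $\|IU\|_{H^{1/2}}\lesssim\delta_0^{-1/2}$, by (4) at scale $\delta_0$. The claim follows from (13) and (18). ∎

## 6. Proof of Theorem A

Let $\gamma^j$ and $\mu_j$ be as in part 1. The tangents $IT^j$ converge in $H^{1/2}$, so
$$\omega(\delta):=\sup_jE(T^j,\delta)^{1/2}\to0\qquad(\delta\to0).$$
Fix $\delta_0\le1$ with $\omega(\delta_0)^2\le\varepsilon_0$, and discard the finitely many $j$ with $l_j>\delta_0$. By Proposition 4 all iterates exist. By the same proposition, the interpolated tangents of all polygons in $\bigcup_j\operatorname{Iso}(\gamma^j)$ lie in one compact set $\mathcal K\subset H^{1/2}$. Constants may now depend on $\mathcal K$ and $\delta_0$.

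For $\eta,\tilde\eta\in\operatorname{Iso}(\gamma^j)$, with tangents $U,\tilde U$, the difference $\eta-\tilde\eta$ is periodic. Set
$$\rho(\eta,\tilde\eta)=\|I(\eta-\tilde\eta)\|_{H^{-1}}.$$
By (6), $\|IU-I\tilde U\|_{H^{-2}}\le\rho$. Comparing $\eta-\tilde\eta$ with its mean gives $|\eta_0-\tilde\eta_0|\lesssim\rho+\|U-\tilde U\|$. On the compact set $\mathcal K$, the identity is uniformly continuous from $H^{-2}$ to $H^{1/2}$. Hence there is a nondecreasing function $\theta$, independent of $j$, with $\theta(0+)=0$ and
$$\operatorname{dist}(\eta,\tilde\eta)+\|\mathcal N(IU)-\mathcal N(I\tilde U)\|_{H^{-1}}\le\theta\big(\rho(\eta,\tilde\eta)\big). \tag{19}$$
Write $\Phi=\Phi_{\mu_j}$ and $\tau=\tau_j$. Proposition 5 gives
$$\rho(\Phi^n\eta,\eta)\le C|n|\tau. \tag{20}$$

### Step 1: comparison with a fixed time step

Fix $s\in(0,\delta_0]$ and let $\Psi=\Phi_{s+is}$, whose time step is $s^2$. Take $j$ so large that $l_j\le s$ and $\tau\le s^3$. Let $\eta\in\operatorname{Iso}(\gamma^j)$ and let $n$ satisfy $|n\tau-s^2|\le\tau$.

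Sum Proposition 5 along $\eta,\Phi\eta,\dots,\Phi^{n-1}\eta$. Use (19) and (20) to replace each nonlinear term by its value at $\eta$. Comparing the result with Proposition 5 for $\Psi$ gives
$$\rho(\Phi^n\eta,\Psi\eta)\le s^2\beta(s),\qquad\beta(s):=C\big(\omega(s)+\theta(Cs^2)+s\big). \tag{21}$$
Note that $\beta(s)\to0$ as $s\to0$.

For $0\le t\le t_*$ put $m=[t/s^2]$ and $n_i=[is^2/\tau]$. Consider the chain of polygons
$$\Psi^i\Phi^{n_m-n_i}\eta,\qquad 0\le i\le m.$$
Since $\Phi$ and $\Psi$ commute, consecutive terms are $\Phi^{n_{i+1}-n_i}\eta^{(i)}$ and $\Psi\eta^{(i)}$, where
$$\eta^{(i)}=\Psi^i\Phi^{n_m-n_{i+1}}\eta\in\operatorname{Iso}(\gamma^j).$$
So (21) applies to each link. Adding the links, and using (20) for the remaining steps, we get
$$\rho\big(\Phi^{[t/\tau]}\eta,\ \Psi^{[t/s^2]}\eta\big)\le t_*\beta(s)+Cs^2. \tag{22}$$
Applying this to $\Phi^{-[t/\tau]}\Psi^{-[t/s^2]}\eta$ proves (22) for $-t_*\le t\le0$ as well.

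### Step 2: the limit $h\to0$ with $s$ fixed

Let $\mu=s\pm is$. We claim that if $\eta^j\in\operatorname{Iso}(\gamma^j)$ converge for $\operatorname{dist}$, then so do $\mathcal B_\mu\eta^j$ and $\mathcal B_\mu^{-1}\eta^j$.

Let $U^j$ be the tangents, with $IU^j\to U$. By (4) and (6), $(U^j)^\flat\to U$ in $L^2$. In particular $|U|=1$, so the limit belongs to $\mathcal X$.

Let $G^j_k=\mu^{-k}L_{k-1}(\mu)\cdots L_0(\mu)$, formed from $\eta^j$. Then
$$(IG^j)'=\mu^{-1}\sigma\big((U^j)^\flat\big)(G^j)^\flat,$$
and the functions $IG^j$ are uniformly Lipschitz on $[0,1]$. By Arzelà–Ascoli and uniqueness for linear equations, they converge uniformly to the invertible solution of $G'=\mu^{-1}\sigma(U)G$, $G(0)=1$.

By the uniform gap in Lemma 3, the eigenvalues of $G(1)$ have different moduli. So both eigenlines of $IG^j(1)$ converge. For either choice, the fields $v^j_k=G^j_kv^j_0$ therefore have uniformly convergent interpolants.

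It follows that the new base points $\eta^j_0-sv^j_0$ converge, and that the new tangents $I(U^j-sDv^j)$ converge in distributions. These tangents lie in $\mathcal K$, so they converge in $H^{1/2}$. This proves the claim.

### Step 3: convergence

By Step 2, $\Psi^m\gamma^j$ converges for each fixed $m\in\mathbb Z$. Only finitely many values $m=[t/s^2]$ occur for $|t|\le t_*$. Since $s$ is arbitrary, (19) and (22) show that $\Phi_{\mu_j}^{[t/\tau_j]}\gamma^j$ is Cauchy for $\operatorname{dist}$, uniformly on $|t|\le t_*$.

Call the limit $S_t\gamma$. It lies in $\mathcal X$, as in Step 2. Interlacing two sequences $(\gamma^j,\mu_j)$ shows that it depends only on $\gamma$ and $t$. This proves part 1.

### Step 4: properties of the limit

By (19) and (20), $S_t\gamma$ is continuous in $t$. Its tangents $T(t)$ lie in $\mathcal K$. Applying part 1 to the polygons $\Phi^{[t'/\tau]}\gamma^j$ gives $S_tS_{t'}=S_{t+t'}$. Summing Proposition 5 and passing to the limit gives
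$$S_t\gamma-\gamma=\int_0^t\mathcal N(T(t'))\,dt'\quad\text{in }H^{-1}, \tag{23}$$
so (1) holds in distributions.

Let $\gamma^{(i)}\to\gamma$ in $\mathcal X$. By part 1, for each $i$ we can choose a polygon and a parameter with $l\le1/i$ whose discrete flow is within $1/i$ of $S_t\gamma^{(i)}$ for $|t|\le t_*$. These polygons converge to $\gamma$. Applying part 1 to them gives $S_t\gamma^{(i)}\to S_t\gamma$, uniformly for $|t|\le t_*$. This proves joint continuity.

### Step 5: smooth data

Let $T(0)$ be smooth, and take its samples as the tangents of $\gamma^j$. For $\mu=h$ the matrix $L_k(\mu)$ has image $T_k$, so $v_k=T_{k-1}$ and
$$\alpha(h)=-\sum\log\big(1-\tfrac14|T_k-T_{k-1}|^2\big).$$
Hence $\|DU\|^2\le4\alpha(h)/h$ throughout $\operatorname{Iso}(\gamma^j)$. The right side tends to $\|T'(0)\|_{L^2}^2$. Therefore $\|T'(t)\|_{L^2}\le\|T'(0)\|_{L^2}$.

We conclude by the usual relative energy argument. Let $W$ be the tangent of the smooth solution with the same data, and put $w=T-W$. Then
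$$\tfrac12\|w\|_{H^1}^2\le J(t):=1+\|T'(0)\|^2_{L^2}-\int\langle T,W-W''\rangle,\qquad J(0)=0.$$
Equation (1) and integration by parts give
$$-\frac d{dt}\int\langle T,W\rangle=\int\det(w,w',W'),$$
$$\frac d{dt}\int\langle T,W''\rangle=-\int\det(w,T',W''')-\int\det(T',W',W'')=-\int\det(w,w',W''').$$
The last equality uses $T'=W'+w'$ and $\int(\det(w,W',W''))'=0$.

Thus $|J'|\le CJ$ on bounded time intervals, and Gronwall's inequality gives $T=W$. By (23), $S_t\gamma$ is the classical solution. This completes part 3.

### Step 6: the semi-discrete flow

Fix $j$ and take $l=h$. The set $Z=\operatorname{Iso}(\gamma^j)$ is compact modulo translations. Since $\alpha(h)<\infty$, no polygon in $Z$ has $T_k=-T_{k-1}$. Simple eigenlines depend smoothly on the matrix, so $\Phi_{h+ir}\eta$ is smooth in $(\eta,r)$ near $Z\times\{0\}$.

In the notation of Proposition 5, (7) gives
$$v_{k+1}=T_k+\frac rh\,\frac{T_k\times T_{k-1}}{1+\langle T_k,T_{k-1}\rangle}+O(r^2).$$
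The same holds for $u$ with $-r$ in place of $r$, and $U_k=T_{k-1}+O(r)$. Hence
$$\Phi_{h+ir}\eta-\eta=-h(v-u)=\tau V(\eta)+O(\tau^2),$$
where $V$ is the vector field (3) and the constant depends on $j$.

So $\Phi_{h+ir}$ is a consistent one-step method for (3), and its iterates stay in $Z$. As $r\to0$ they converge to the solution of (3), locally uniformly in time. Choose $r_j\le h_j$ so small that the error is at most $1/j$ for $|t|\le j$. Part 1 then gives part 2.

### Step 7: sharpness

Let $k\in2\pi\mathbb N$, $c=\sqrt{1-1/k}$ and $\phi=kx-ck^2t$. The helices
$$\gamma^{(k)}(x,t)=\big(k^{-3/2}\sin\phi,\ -k^{-3/2}\cos\phi,\ cx+t\big)$$
have unit speed and solve (1). As $k\to\infty$, their initial tangents converge weakly in $H^{1/2}$ to $e_3$, and the initial curves converge to the stationary line $xe_3$. At time $t$, however, the curves converge to $(x+t)e_3$.

By part 1, we can choose polygons and parameters with $l\le1/k$ whose discrete flows are within $1/k$ of $\gamma^{(k)}$ for $|t|\le1$. These prove part 4. ∎

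This sliding is the mechanism of [JS, Theorem 2]. In their example even the tangents converge to the wrong limit.

## 7. Proof of Theorem B

Here $h=1$ and $\gamma$ is regular. We use the standard device of polynomial Killing fields, together with the factorization idea of [HSS].

### The hierarchy

Work with formal power series in $\zeta-1$. The matrix $L_k$ maps a formal line whose constant term is not $-T_k$ to one whose constant term is $T_k$. It raises the order of contact of two such lines by one, because $\det L_k=\zeta^2-1$.

By regularity, iterating from far to the left therefore converges to formal lines $e_k$ with constant terms $T_{k-1}$ and $L_ke_k=e_{k+1}$. Iterating the adjugates $\zeta-\sigma(T_k)$ from the right gives lines $f_k$ with constant terms $-T_k$ and $L_kf_k\subset f_{k+1}$.

Define $Y_k=\sum_jY^{(j)}_k(\zeta-1)^j$ by letting $\sigma(Y_k)$ be $1$ on $e_k$ and $-1$ on $f_k$. Each coefficient depends on finitely many neighbouring tangents, and $Y^{(0)}$ is as stated in §2. In quaternionic notation, $Y$ solves
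$$X_{k+1}(\lambda+T_k)=(\lambda+T_k)X_k. \tag{24}$$

Every traceless formal solution $X$ of (24) equals $Y$ times a scalar series independent of $k$. Indeed, at $\zeta=1$ equation (24) forces $X_k$ to preserve the distinct lines $T_{k-1}$ and $-T_k$. So its constant term is $c_kY_k^{(0)}$, and (24) gives $c_{k+1}=c_k$. Subtract $c_0Y$, divide by $\zeta-1$, and repeat.

A *Killing field* is a nonzero solution of (24) that is polynomial in $\lambda$, with coefficients in $\mathbb R^3=\operatorname{Im}\mathbb H$.

### Step 1: $n$-invariance is equivalent to having a Killing field of degree at most $n$

Suppose $\gamma$ is $n$-invariant. Let $Q_k$ be the product of the $n$ factors $\lambda-r-lv_k$, and let the final tangents be $R^{-1}T_kR$. Then $RQ_k$ solves (24). Its real part is independent of $k$, so its imaginary part also solves (24). This part is nonzero, since otherwise $R$ and $Q_k$ would be scalar.

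Conversely, let $X$ be a Killing field of degree at most $n$. Choose $b\in\mathbb R$ with $X_0(b)\ne0$, and put $P_k=C(\lambda-b)^n+X_k$. For large real $C$, the polynomial $\det P_k$ has degree $2n$ and no zero on $\mathbb R\cup\{\pm i\}$. It is independent of $k$.

Choose a zero $\lambda=-i\mu$ with $\operatorname{Re}\mu>0$, and a line $v_0$ in the kernel of $P_0$ there. Transport it by the invertible matrices $L_k(\mu)$. By (24), each $v_k$ lies in the kernel of $P_k(-i\mu)$. By Lemma 1 these lines define a Bäcklund transform.

Right division of $P_k$ by $\lambda-r-lv_k$ leaves a constant remainder that annihilates $v_k$, so the remainder is zero. The quotient $\tilde P_k$ satisfies $\tilde P_{k+1}\tilde L_k=L_k\tilde P_k$. Its kernels are therefore transported by $\tilde L_k$, and we can repeat the construction.

After $n$ steps we reach nonzero constants $R_k$ with $R_{k+1}L_k^{(n)}=L_kR_k$. Hence $R_k=R$ is independent of $k$, and $T^{(n)}_k=R^{-1}T_kR$. The product $R^{-1}P_k$ is not scalar: otherwise $P_k$ would vanish at $b$, where its real part does.

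### Step 2: Killing fields and rigid motions

The point $\zeta=1$ is $\lambda=-i$. Let $c(\lambda)$ be a scalar principal part at $-i$ of order at most $m$. Let $V_k$ be the principal part of $cY_k$ at $-i$, plus the conjugate principal part at $i$. Then $V_k$ is $\mathbb R^3$-valued for real $\lambda$. Put
$$W_k=\lim_{\lambda\to\infty}\lambda V_k=2\operatorname{Re}\operatorname{Res}_{-i}(cY_k).$$
As $c\neq0$ varies, $W$ runs through exactly the nontrivial combinations in the theorem.

The rational function $V_{k+1}(\lambda+T_k)-(\lambda+T_k)V_k$ has no poles, by (24). So it equals its value at infinity, which is $W_{k+1}-W_k$.

The field $W$ is an infinitesimal rigid motion exactly when $W_{k+1}-W_k=\Omega T_k-T_k\Omega$ for a constant $\Omega\in\mathbb R^3$. This holds exactly when $V-\Omega$ solves (24). In that case $(1+\lambda^2)^m(V-\Omega)$ is a Killing field of degree at most $2m$. For a translation we take $\Omega=0$, and the degree is at most $2m-1$.

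Conversely, let $X$ be a Killing field of degree at most $2m$. At $-i$, the function $X/(1+\lambda^2)^m$ is a scalar Laurent series times $Y$. By partial fractions it equals $V-\Omega_k$ for some $c$, where $-\Omega_k$ is the coefficient of $\lambda^{2m}$ in $X_k$. By (24), $\Omega_k=\Omega$ is independent of $k$, and it vanishes if $\deg X<2m$.

If $c\neq0$, this gives the required combination. If $c=0$, then $\Omega\ne0$ commutes with every $T_k$. The polygon is then a straight line, and $\operatorname{Re}Y^{(0)}$ translates it. Together with Step 1, this proves Theorem B. ∎
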